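\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfC}{\mathbf{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

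\title{{\Large\bf Survival criteria and complete convergence for the contact process on dynamical random trees}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the contact process on a supercritical Bienaym\'e-Galton-Watson tree whose edges open and close at random, with a connection probability and an update speed that depend monotonically on the degrees. The classical and the degree-penalised contact process are special cases, and no moment condition is imposed. We give a necessary and sufficient condition for each type of survival. Counting only vertices of one fixed degree, the process survives if and only if, in some generation, the expected number of vertices ever infected exceeds one. It survives strongly if and only if the same holds for the vertices infected in both of two independent epidemics on the same tree. From this we determine the long-term behaviour at every infection rate, including the two critical ones. Between the critical values we identify the Hausdorff dimension of the limit set, which is at most half that of the boundary. Above them we prove complete convergence on almost every tree. On regular trees we show that, whatever the edge dynamics, a process that can survive has a weak survival phase. As an application we disprove a conjecture on immunisation.\\[0.5em]
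{\footnotesize\textit{2020 Mathematics Subject Classification --} Primary 60K35, Secondary 60J80, 60K37}
\end{abstract}

\section{Introduction}

The contact process, introduced by Harris \cite{Harris}, describes an infection that crosses the edges of a graph at rate $\lambda$ and is cured at rate one. On a tree it can behave in three ways. It may die out, it may \emph{survive weakly} by escaping to infinity, or it may \emph{survive strongly} and keep returning to its origin. Two critical values $\lambda_1\le\lambda_2$ separate these regimes.

On regular trees all three regimes are well understood, see \cite{LiggettBook}. The critical values are distinct \cite{Pemantle,Liggett96,Stacey}, and the process dies out at $\lambda_1$ \cite{Pemantle,MSZ}. It does not survive strongly at $\lambda_2$, and above $\lambda_2$ it obeys the complete convergence theorem \cite{Zhang,SS98}. In between, it reaches a part of the boundary that has at most half the full dimension \cite{LalleySellke,Lalley}. A characterisation of $\lambda_2$ on regular and periodic trees was recently given in \cite{Fernley}. Some homogeneity is needed for such results: there are trees on which the process survives strongly but complete convergence fails \cite{SS97}.

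On Bienaym\'e-Galton-Watson (BGW) trees most work concerns the existence of a subcritical phase. Huang and Durrett \cite{HD} and Bhamidi, Nam, Nguyen and Sly \cite{BNNS} showed that $\lambda_1>0$ exactly when the offspring distribution has an exponential moment. The earlier work closest to ours is that of Huang \cite{Huang}. She proved that on BGW trees the process dies out at $\lambda_1$, does not survive strongly at $\lambda_2$, and has a continuous survival probability.

A second line of research lets the edges change over time. Linker and Remenik \cite{LR} ran the process on dynamical percolation and found \emph{immunisation}, meaning extinction at every infection rate. On $\mathbb Z^d$, Seiler and Sturm \cite{SeilerSturm} proved extinction at criticality and complete convergence for this model. Cardona-Tob\'on, Ortgiese, Seiler and Sturm \cite{COSS} combined the two themes in a model of degree-dependent dynamical percolation on a BGW tree. Its formal limit for infinitely fast updates is the penalised contact process of Bartha, Komj\'athy and Valesin \cite{BKV}. The results of \cite{COSS} are sufficient conditions for the critical values to be zero, positive or finite.

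In this article we describe the model of \cite{COSS} at every infection rate, for every supercritical offspring distribution and all monotone kernels. Our first main result (Theorem~\ref{thm:criteria}) characterises survival and strong survival by the first and the second moment of one family of hitting probabilities. The second (Theorem~\ref{thm:phases}) gives the long-term behaviour in each regime. The third (Theorem~\ref{thm:regular}) shows that the double phase transition on regular trees persists under arbitrary dynamical percolation.

For the classical process, the behaviour at the critical values and the continuity of the survival probability are Huang's results. To our knowledge the criterion for strong survival, the dimension formula and the complete convergence theorem are new even for the classical process on BGW trees.

\section{Model dynamics}

Let $\zeta$ take values in $\IN_0$, put $\pi_j=\IP(\zeta=j)$, and assume that $\mu=\IE[\zeta]\in(1,\infty]$. Let $\cT$ be a BGW tree with root $\rho$ and offspring distribution $\zeta$. A vertex $x$ has generation $|x|$ and $\zeta_x$ children, and $\cT_x$ is the subtree formed by $x$ and its descendants. We write $\cV_r$ for generation $r$.

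We set $D_x=\zeta_x+1$ for every vertex, including the root, so that each $\cT_x$ is an exact copy of the whole model. In \cite{COSS} the root has degree $\zeta_\rho$ instead. This affects only the edges at the root, and makes no difference for constant kernels.

The edge dynamics are governed by two symmetric functions. The \emph{connection probability} $p:\IN^2\to(0,1]$ is non-increasing in both arguments. The \emph{update speed} $v:\IN^2\to(0,\infty)$ is either non-increasing in both or non-decreasing in both. Each edge $\{x,y\}$ is updated at rate $v(D_x,D_y)$, after which it is open with probability $p(D_x,D_y)$ and closed otherwise. We write $\bfB_t$ for the set of open edges and start it in its stationary product law $\beta_\cT$.

The set of infected vertices is $\bfC_t$. An infected vertex recovers at rate one and infects across each open edge at rate $\lambda$. Unless stated otherwise, $\bfC_0=\{\rho\}$. The case $p\equiv1$ is the classical contact process. We also allow $v\equiv\infty$, which stands for the \emph{penalised contact process} with edge rates $\lambda p(D_x,D_y)$; in that case $\bfB$ is dropped from all statements. The construction in Section~\ref{sec:graphical} needs no non-explosion assumption.

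We write $\IP$ for the joint law of the tree and the process, and $\IP_\cT$ for the law given the tree. The process \emph{survives} if $\bfC_t\neq\emptyset$ for all $t$. It \emph{survives strongly} if $\rho\in\bfC_t$ for arbitrarily large $t$. Let
\[
\theta(\lambda)=\IP(\text{survival}),\qquad
\lambda_1=\inf\{\lambda:\theta(\lambda)>0\},\qquad
\lambda_2=\inf\{\lambda:\IP(\text{strong survival})>0\}.
\]
Let $\theta_\cT(C)$ be the $\IP_\cT$-probability of survival from $\bfC_0=C$. Let $\bar\nu_\cT$ be the upper invariant law, that is, the weak limit of $(\bfC_t,\bfB_t)$ when all vertices are initially infected.

Finally, let $\bfA=\bigcup_{t\ge0}\bfC_t$. The boundary $\partial\cT$ is the set of infinite rays from $\rho$. Two rays whose last common vertex is $x$ are at distance $e^{-|x|}$. The \emph{limit set} $\Lambda\subset\partial\cT$ consists of the rays contained in $\bfA$, and $\dim$ denotes Hausdorff dimension. Almost every infinite tree has $\dim\partial\cT=\log\mu$ \cite{Hawkes}.

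\section{Main results}

Let $k=\min\{j\ge1:\pi_j>0\}$. We write
\[
\IP^*=\IP(\,\cdot\mid\zeta_\rho=k),\qquad \cV^*_r=\{x\in\cV_r:\zeta_x=k\},\qquad h(x)=\IP_\cT(x\in\bfA),
\]
and for $i\in\{1,2\}$ we define
\begin{equation}\label{eq:mi}
m_i(r)=\IE^*\Big[\sum_{x\in\cV_r^*}h(x)^i\Big],\qquad
\psi_i=\psi_i(\lambda)=\sup_{r\ge1}m_i(r)^{1/r}.
\end{equation}
Thus $m_1(r)$ is the expected number of vertices of $\cV_r^*$ that are ever infected. Likewise $m_2(r)$ is the expected number infected in both of two epidemics that are independent given the tree. By Lemma~\ref{lem:supermult}, the supremum in \eqref{eq:mi} is a limit.

\begin{theorem}\label{thm:criteria}
Let $\lambda>0$.
\begin{itemize}
\item[(i)] The process survives with positive probability if and only if $m_1(r)>1$ for some $r$.
\item[(ii)] It survives strongly with positive probability if and only if $m_2(r)>1$ for some $r$. In that case $\psi_1=\psi_2=\mu$.
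\item[(iii)] If either type of survival has positive probability, then it also has positive probability at some rate $\lambda'<\lambda$, with the infection confined to vertices of degree at most some $L<\infty$.
\end{itemize}
\end{theorem}

These criteria lead to a description of all three regimes.

\begin{theorem}\label{thm:phases}
The function $\theta$ is continuous on $[0,\infty)$. For each $\lambda\in(0,\infty)$, the following holds for almost every infinite tree.
\begin{itemize}
\item[(i)] If $\lambda\le\lambda_1$, the process dies out almost surely.
\item[(ii)] If $\lambda_1<\lambda\le\lambda_2$, the process survives with positive probability, but almost surely each vertex is eventually healthy forever. Almost surely on survival,
\[
0<\dim\Lambda=\log\psi_1(\lambda)\le\tfrac12\log\mu .
\]
\item[(iii)] If $\lambda>\lambda_2$, the process survives with positive probability. Almost surely on survival, every vertex is infected at arbitrarily late times, so that $\Lambda=\partial\cT$. Moreover, from every finite initial set $C$,
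\begin{equation}\label{eq:cc}
(\bfC_t,\bfB_t)\ \Longrightarrow\ \theta_\cT(C)\,\bar\nu_\cT+\big(1-\theta_\cT(C)\big)\,\delta_\emptyset\otimes\beta_\cT
\qquad\text{as }t\to\infty.
\end{equation}
\end{itemize}
\end{theorem}

In particular, complete convergence to a non-trivial limit holds exactly when $\lambda>\lambda_2$. On a regular tree the middle regime is present whenever survival is possible at all.

\begin{theorem}\label{thm:regular}
Let $\zeta\equiv d\ge2$, and let $p\in(0,1]$ and $v\in(0,\infty)$ be constant. If $\lambda_1<\infty$, then $\lambda_1<\lambda_2$. If $\lambda_2<\infty$, then at $\lambda=\lambda_2$ we have $\dim\Lambda=\frac12\log d$ almost surely on survival.
\end{theorem}

Our last result concerns the main example of \cite{COSS},
\begin{equation}\label{eq:example}
p(n,m)=1\wedge\kappa\big((n\wedge m)^\sigma(n\vee m)\big)^{-\alpha},\qquad v(n,m)=\nu\,(n\vee m)^\eta,
\end{equation}
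where $\alpha\ge0$, $\sigma\in[0,1]$, $\eta\in\IR$ and $\kappa,\nu>0$.

\begin{corollary}\label{cor:immun}
Assume \eqref{eq:example} and $\pi_0=0$. Suppose that for some $a\in(0,\frac12)$,
\[
\limsup_{N\to\infty}\frac{\log\pi_N}{N^{1-2a}}=0\qquad\text{and}\qquad\eta\ge\alpha(1+\sigma)-a .
\]
Then $\lambda_2<\infty$ for all $\kappa,\nu>0$.
\end{corollary}

\subsection{Heuristics for the random tree}

\textbf{One-way trips.} When the infection first enters a vertex, neither the subtree below it nor the edge dynamics in that subtree have had any influence. Hitting probabilities therefore multiply along a line of descent. If $m_1(r)>1$, this produces a supercritical branching process inside the epidemic. Conversely, a surviving infection keeps entering fresh subtrees and eventually survives in many of them, which forces $m_1(r)\to\infty$.

\textbf{Round trips.} To be at the root at a late time, the infection can walk down to some $x$, persist in $\cT_x$, and walk back. By time reversal the two walks are equally likely on the given tree, which explains the square in $m_2$. If $m_2(r)>1$, the probability of persisting at the root obeys a supercritical recursion. Conversely, strong survival infects every vertex, so $m_2(r)$ then grows like $\mu^r$.

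\textbf{Regeneration.} The edge leading to $x$ depends on $D_x$, so the degree of a newly infected vertex is biased. We therefore restart only at vertices with $k$ children. Monotonicity of the kernels makes these, up to a constant, the easiest non-leaves to infect.

\subsection{Heuristics for the regular tree}

For static edges one shows that a weighted count of infected vertices is submultiplicative and tends to zero at $\lambda_1$. With dynamical edges, submultiplicativity holds only if all edges are initially open. We compare this start with the one where all edges are closed. The comparison works when the weighted count grows more slowly than the edges forget their initial state. We arrange this by raising the recovery rate until the growth rate is zero.

\medskip
\textbf{Outline of the article.} Section~\ref{sec:discussion} discusses the results. Section~\ref{sec:prelim} sets up the graphical representation and the regeneration argument. Theorems~\ref{thm:criteria} and~\ref{thm:phases} and Corollary~\ref{cor:immun} are proved in Section~\ref{sec:random}, and Theorem~\ref{thm:regular} in Section~\ref{sec:regular}.

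\section{Discussion}\label{sec:discussion}

\subsection{Discussion for constant kernels}

If $p$ and $v$ are constant, as for the classical process, the restriction to $k$ children can be dropped. Put $\tilde m_i(r)=\IE[\sum_{x\in\cV_r}h(x)^i]$. This sequence is supermultiplicative, by the proof of Lemma~\ref{lem:supermult}. Since $h(x)$ does not depend on $\zeta_x$, we have $m_i(r)\le\tilde m_i(r)$. Passing to the first child of the root gives $m_i(r+1)\ge c\,\tilde m_i(r)$. Hence both sequences have growth rate $\psi_i$, and
\[
\lambda_i=\inf\Big\{\lambda:\ \IE\Big[\sum_{x\in\cV_r}\IP_\cT(x\in\bfA)^i\Big]>1\text{ for some }r\Big\},\qquad i=1,2.
\]
On a regular tree, $h(x)$ decays like $b^{|x|}$ for some $b=b(\lambda)$. The two criteria then become the known conditions $b>1/d$ and $b>1/\sqrt d$, see \cite{LalleySellke,Lalley}. On a random tree a single decay rate is not enough, because $h(x)$ is itself random.

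If $\zeta$ has no exponential moment, the classical process has $\lambda_2=0$ \cite{HD}. In that case \eqref{eq:cc} holds for every $\lambda>0$.

\subsection{Discussion of immunisation}

Conjecture~2 of \cite{COSS} concerns power-law offspring distributions and $\alpha\ge1$. It predicts that $\lambda_1=\infty$ once $\kappa$ and $\nu$ are small enough. Corollary~\ref{cor:immun} shows that this is false whenever $\pi_0=0$ and $\eta>\alpha(1+\sigma)-\frac12$. For stretched exponential tails and large $\eta$, it also gives a negative answer to Problem~4 of \cite{COSS}. The different convention at the root does not matter here, since the subtrees below the root in \cite{COSS} are copies of our model.

The conjecture was motivated by the fact that hubs have few open edges at any given time. At a large infection rate, however, what counts is the rate $pv$ at which edges open.

\subsection{Scope of the results}

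The criteria of Theorem~\ref{thm:criteria} are exact, and by Proposition~\ref{prop:block} they can be verified on a finite piece of the tree. They are not closed-form conditions on $\zeta$, $p$ and $v$. We do not decide for which random trees $\lambda_1<\lambda_2$. Below $\lambda_1$ we obtain only $\psi_1\le1$, which leaves the following question.

\begin{problem}
Is $\psi_1(\lambda)<1$ for every $\lambda<\lambda_1$, for all offspring distributions?
\end{problem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphical representation}\label{sec:graphical}

Given $\cT$, we take independent Poisson processes on the whole time axis $\IR$. Each vertex carries \emph{recovery marks} at rate one. Each edge $e$ carries \emph{opening marks} at rate $pv$, \emph{closing marks} at rate $(1-p)v$ and \emph{infection marks} at rate $\lambda$. An edge is open if the most recent of its opening and closing marks is an opening mark. The infection marks at which $e$ is open are its \emph{transmissions}. If $v\equiv\infty$, the transmissions form a Poisson process of rate $\lambda p$. We couple all values of $\lambda$ by giving the infection marks uniform labels in $(0,\infty)$ and keeping those with label at most $\lambda$.

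An \emph{infection path} moves forward in time, avoids recovery marks, and makes finitely many jumps, each across an edge at one of its transmissions. We write $(x,s)\to(y,t)$ if such a path joins the two points. Then $\bfC_t$ is the set of $y$ with $(x,0)\to(y,t)$ for some $x\in\bfC_0$. Let $\bar\bfC_t$ be the set of $y$ such that $(y,t)$ is reached by paths starting arbitrarily early. The pair $(\bar\bfC_t,\bfB_t)$ has law $\bar\nu_\cT$.

We use four standard facts.
\begin{itemize}
\item[(F1)] Given $\cT$, the joint law of the recovery marks, the transmissions and $\bfB$ is invariant under time shifts and time reversal. It is mixing under shifts. In particular $(x,0)\to(y,t)$ and $(y,0)\to(x,t)$ are equally likely, also when paths are confined to a given subgraph.

\item[(F2)] Connection events increase with the opening and infection marks, and decrease with the closing and recovery marks. They are therefore positively correlated under $\IP_\cT$, by the Harris--FKG inequality for Poisson processes \cite[Theorem~20.4]{LP}.

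\item[(F3)] Let $\tau$ be a time determined by $\zeta_x$ and by the tree and marks outside $\cT_x$, where the edge from $x$ to its parent counts as outside. Given these data, $\cT_x$ with its marks shifted by $\tau$ is a copy of the whole system, conditioned on the root having $\zeta_x$ children. The first arrival at $x$ of an infection from outside $\cT_x$ is such a time.

\item[(F4)] Confine the process to a connected subgraph $H$, and suppose that it infects some vertex at arbitrarily late times. Then almost surely it infects every vertex of $H$ at arbitrarily late times. Moreover, every neighbour of $H$ is reached by a path that stays in $H$ until its last jump.
\end{itemize}
To see (F4), fix an edge $\{x,y\}$ and a stopping time at which $x$ is infected. Whatever the past, with probability bounded below the edge transmits within one time unit and before $x$ recovers. Now apply the conditional Borel--Cantelli lemma.

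\subsection{Properties of $(\bfC,\bfB)$ on $\cT$}

For a Borel set $I\subset\IR$, let $q(n,m;I)$ be the probability that an edge with degrees $n$ and $m$ has a transmission in $I$.

\begin{lemma}\label{lem:compare}
There is $K=K(\lambda)\ge1$ such that $q(n,m;I)\le K\,q(n,k+1;I)$ for all $n\ge1$, all $m\ge k+1$ and all $I$.
\end{lemma}

\begin{proof}
We may assume that $I$ is bounded. If $v\equiv\infty$, then $q=1-e^{-\lambda p|I|}$ and we can take $K=1$.

Suppose that $v$ is non-increasing. The updates of the edge cut $\IR$ into intervals $J$, and
\[
1-q=\IE\Big[\prod_J\big(1-p+pe^{-\lambda|I\cap J|}\big)\Big].
\]
This is non-increasing in $p$. An additional update cannot increase the product, because for $s,t\in[0,1]$
\[
(1-p+pst)-(1-p+ps)(1-p+pt)=p(1-p)(1-s)(1-t)\ge0.
\]
So $q$ is non-decreasing in both $p$ and $v$, and again $K=1$ works.

Suppose that $v$ is non-decreasing, so that $v\ge v_0:=v(1,1)$. Let $N$ be the number of transmissions in $I$ for degrees $(n,k+1)$, and let $z=\IE[N]=\lambda p(n,k+1)|I|$. The states of the edge at times $s$ and $t$ have covariance at most $p(n,k+1)e^{-v_0|s-t|}$. Hence $\IE[N^2]\le z+z^2+2z\lambda/v_0$, and the Cauchy--Schwarz inequality gives
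\[
q(n,k+1;I)\ge\frac{z}{1+z+2\lambda/v_0}\ge\frac{z\wedge1}{2+2\lambda/v_0}.
\]
On the other hand $q(n,m;I)\le z\wedge1$, since $p$ is non-increasing.
\end{proof}

Let $\cT^{(r)}$ consist of the generations $0,\dots,r-1$ together with the leaves of generation $r$. Start the process from a finite set $C$, and let $r$ exceed the generation of every vertex of $C$. A non-leaf $x\in\cV_r$ is a \emph{pioneer} if it is reached by an infection path that stays in $\cT^{(r)}$ until its last jump. Let $\tau_x$ be the earliest arrival time of such a path. Given an event $\cE$ concerning the tree and its marks, we call $x$ an \emph{$\cE$-pioneer} if, in addition, $\cT_x$ with its marks shifted by $\tau_x$ belongs to $\cE$.

\begin{lemma}\label{lem:pioneer}
If $\IP^*(\cE)>0$, then almost surely on $\{|\bfA|=\infty\}$ there are $\cE$-pioneers in infinitely many generations.
\end{lemma}

\begin{proof}
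Let $\cF_r$ be generated by $\cT^{(r)}$, the offspring numbers of its vertices, and the marks on its vertices and edges. These $\sigma$-algebras increase and generate the whole system. For a non-leaf $x\in\cV_r$ with parent $y$, let $I_x$ be the set of times at which the process confined to $\cT^{(r)}$ infects $y$. This set is $\cF_r$-measurable, and $x$ is a pioneer exactly when $\{x,y\}$ has a transmission in $I_x$.

Given $\cF_r$, different non-leaves $x\in\cV_r$ behave independently. By Lemma~\ref{lem:compare}, the conditional probability $u_x$ that $x$ is a pioneer is at most $Kq(D_y,k+1;I_x)$. By (F3), the conditional probability that $x$ is an $\cE$-pioneer is at least
\[
\pi_k\,q(D_y,k+1;I_x)\,\IP^*(\cE)\ \ge\ c\,u_x,\qquad c:=\pi_k\IP^*(\cE)/K .
\]
If $\bfA$ is infinite, some infection path reaches generation $r+1$. The first non-leaf of $\cV_r$ on that path is a pioneer. Let $G_n$ be the event that there is an $\cE$-pioneer in some generation $\ge n$. The map $s\mapsto1-\prod_x(1-su_x)$ is concave on $[0,1]$, so for $r\ge n$
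\[
\IP(G_n\mid\cF_r)\ge1-\prod_x(1-cu_x)\ge c\Big(1-\prod_x(1-u_x)\Big)\ge c\,\IP(|\bfA|=\infty\mid\cF_r).
\]
Letting $r\to\infty$, L\'evy's zero-one law shows that $G_n$ occurs almost surely on $\{|\bfA|=\infty\}$.
\end{proof}

In the Ulam--Harris labelling there are only countably many finite sets $C$. So for almost every tree the lemma holds under $\IP_\cT$ for all of them.

The lemma also shows that survival and $\{|\bfA|=\infty\}$ agree almost surely. Indeed, a process confined to a finite set dies out. For the converse, let $\cE$ be the event that the root has no recovery mark in $[0,n]$, with $n$ arbitrary.

\begin{lemma}\label{lem:transfer}
\begin{itemize}
\item[(i)] Each of the events survival, strong survival and $\{\dim\Lambda>s\}$ has positive probability under $\IP$ if and only if it has under $\IP^*$.
\item[(ii)] Let $\mathcal P$ be a set of trees with $\IP(\cT\in\mathcal P)>0$. Almost surely, for every $u$ with $\cT_u$ infinite and every $N$, infinitely many generations contain at least $N$ vertices $y\in\cT_u$ with $\cT_y\in\mathcal P$.
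\end{itemize}
\end{lemma}

\begin{proof}
(i) One direction follows from $\IP\ge\pi_k\IP^*$. For the other, work under $\IP^*$. The first child $u$ of the root is infected with positive probability, whatever $\zeta_u$ is. By (F3), the event then has positive probability of occurring in $\cT_u$, and it passes from $\cT_u$ to $\cT$. For strong survival this last step uses (F4).

(ii) If $\cT_u$ is infinite, its generation sizes tend to infinity. Given the size of a generation, the number of its vertices $y$ with $\cT_y\in\mathcal P$ is binomial with success probability $\IP(\cT\in\mathcal P)$.
\end{proof}

\begin{lemma}\label{lem:supermult}
For $i=1,2$ we have $m_i(r+s)\ge m_i(r)m_i(s)$, and $\psi_i=\lim_r m_i(r)^{1/r}$. Moreover $\psi_2\le\psi_1\le\mu$ and $\psi_1^2\le\mu\psi_2$.
\end{lemma}

\begin{proof}
Let $x\in\cV_r^*$ and $y\in\cT_x$. Restarting at the first infection of $x$ gives $h(y)\ge h(x)h_x(y)$, where $h_x$ is the analogue of $h$ in $\cT_x$. The factor $h(x)$ depends on $\cT_x$ only through $\zeta_x=k$. We sum the $i$-th powers and take expectations to obtain supermultiplicativity. The limit then exists by Fekete's lemma. The remaining claims follow from $h\le1$, the bound $\IE^*|\cV_r^*|\le k\mu^{r-1}$, and the Cauchy--Schwarz inequality.
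\end{proof}

\section{Proofs in the random tree setting}\label{sec:random}

\subsection{Reduction to a finite block}

Fix integers $r,S\ge1$ and $L\ge k$, and a rate $\lambda'$. The \emph{block} $\cH$ is the set of $y$ with $|y|<r$ such that $y$ and all its ancestors have at most $L$ children. Its \emph{exits} are the vertices of $\cV_r^*$ whose parent lies in $\cH$. They form a set $\cX$ with $|\cX|\le L^r$. For $x\in\cX$ let
\[
g(x)=\max_{s\in\{1,\dots,S\}}\IP_\cT\big((\rho,0)\to(x,s)\text{ in }\cH\cup\{x\}\text{ at rate }\lambda'\big),
\]
and let $s(x)$ be the smallest maximiser. These quantities depend only on the offspring numbers in generations $0,\dots,r$. Given those numbers, the trees $\cT_x$, $x\in\cX$, are independent with law $\IP^*$.

\begin{proposition}\label{prop:block}
Let $i\in\{1,2\}$ and $1\le a<\psi_i(\lambda)$. Then there are $r,S,L$ and $\lambda'<\lambda$ such that
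\begin{equation}\label{eq:block}
\IE^*\Big[\sum_{x\in\cX}g(x)^i\Big]>a^r .
\end{equation}
\end{proposition}

\begin{proof}
Choose $b\in(a,\psi_i)$ and $r_0$ with $m_i(r_0)>b^{r_0}$. Call a path from $(\rho,0)$ \emph{admissible} if it lasts at most $S_0$ time units, uses only labels $\le\lambda'$, and visits only vertices of generation at most $R$ with at most $L$ children. Let $h'(x)$ be the $\IP_\cT$-probability that an admissible path reaches $x$. By monotone convergence we can choose integers $S_0,R,L$ and a rate $\lambda'<\lambda$ with
\[
\IE^*\Big[\sum_{x\in\cV^*_{r_0}}h'(x)^i\Big]>b^{r_0}.
\]

Let $y\in\cV^*_{nr_0}$ be such that its ancestors in generations $r_0,2r_0,\dots$ also have $k$ children. We try to reach $y$ by $n$ consecutive admissible paths. Each starts at the first arrival at one of these ancestors, and is admissible in the subtree of that ancestor. By (F3) the probabilities multiply, as in Lemma~\ref{lem:supermult}. So the expected sum over $y$ of their $i$-th powers is at least $b^{nr_0}$.

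From $y$ we continue straight down for $R$ generations, along first children, within one time unit. We require each of these $R$ vertices to have $k$ children. This costs a constant factor that does not depend on $n$. The endpoint $x$ lies in generation $r:=nr_0+R$.

The first $n$ pieces stay in generations at most $(n-1)r_0+R<r$. Hence $x$ is an exit, and the whole path stays in $\cH$ until its last jump, which happens by time $nS_0+1$.

With probability $e^{-1}$, the vertex $x$ has no recovery mark in the time unit after its first infection in $\cH\cup\{x\}$. It is then infected at one of the times $1,\dots,S$, where $S:=nS_0+2$. One of these times carries at least a fraction $1/S$ of the probability. Therefore
\[
\IE^*\Big[\sum_{x\in\cX}g(x)^i\Big]\ge c\,b^{nr_0}(eS)^{-i},
\]
with $c>0$ independent of $n$. For large $n$ this exceeds $a^{nr_0+R}$.
\end{proof}

\subsection{Weak survival and the limit set}

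\begin{proposition}\label{prop:weak}
\begin{itemize}
\item[(i)] If $\psi_1(\lambda)>1$, then survival has positive probability at some $\lambda'<\lambda$, using only vertices of bounded degree.
\item[(ii)] If $\theta(\lambda)>0$, then $\psi_1(\lambda)>1$, and $\dim\Lambda=\log\psi_1(\lambda)$ almost surely on survival.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Take $1\le a<\psi_1$ and a block satisfying \eqref{eq:block} with $i=1$. Under $\IP^*$ we build a branching process of space-time points, starting from $(\rho,0)$. The children of $(y,t)$ are the points $(x,t+s(x))$, where $x$ is an exit of the block of $\cT_y$ and $(y,t)\to(x,t+s(x))$ within that block and $x$, at rate $\lambda'$.

Different individuals use disjoint sets of edges. They use the recovery marks of a shared vertex in disjoint time intervals. By (F1), this is a BGW process, with bounded offspring numbers of mean $m>a^r$. It survives with positive probability, which proves (i).

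By Hawkes' theorem \cite{Hawkes}, the boundary of this BGW process has dimension $\log m$ on survival. One of its generations spans $r$ generations of $\cT$, so it yields a subset of $\Lambda$ of dimension $r^{-1}\log m$. We record that
\begin{equation}\label{eq:dimlower}
\IP^*(\dim\Lambda>\log a)>0\qquad\text{whenever }1\le a<\psi_1 .
\end{equation}

(ii) Let $N_r$ be the number of non-leaves in $\bfA\cap\cV_r$. A vertex $x\neq\rho$ is infected exactly when the edge to its parent transmits at a time when the process confined to $\cT\setminus\cT_x$ infects that parent. This set of times is independent of $\zeta_x$ and of the marks on the edge. Lemma~\ref{lem:compare} therefore gives
\begin{equation}\label{eq:Nr}
\IE^*[N_r]\le K\pi_k^{-1}\,m_1(r)\le K\pi_k^{-1}\,\psi_1^{\,r}.
\end{equation}

Choose $j\ge1$ with $\pi_j>0$ such that survival has positive probability given $\zeta_\rho=j$, and fix $M$. Since $\mu>1$, with positive $\IP^*$-probability some generation contains $M$ pioneers with $j$ children each. By (F3), the processes in their subtrees then all survive with positive probability. So the event
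\[
\cE=\{N_r\ge M\text{ for all large }r\}
\]
has positive $\IP^*$-probability. By Lemma~\ref{lem:pioneer}, it holds almost surely on survival.

Thus $N_r\to\infty$ on survival, an event of positive $\IP^*$-probability by Lemma~\ref{lem:transfer}(i). Fatou's lemma and \eqref{eq:Nr} give $m_1(r)\to\infty$, and hence $\psi_1>1$.

The set $\Lambda$ is covered by $N_r$ sets of diameter at most $e^{-r}$. By \eqref{eq:Nr}, we have $\dim\Lambda\le\log\psi_1$ almost surely under $\IP^*$. By Lemma~\ref{lem:transfer}(i), the same holds under $\IP$. The matching lower bound on survival follows from \eqref{eq:dimlower} and Lemma~\ref{lem:pioneer}, on letting $a\uparrow\psi_1$.
\end{proof}

\subsection{Strong survival}

Write $f_\cT(t)=\IP_\cT((\rho,0)\to(\rho,t))$. The recursion in the next proof goes back to Pemantle \cite[Lemma~2.4]{Pemantle}, and its use with time reversal to Salzano and Schonmann \cite{SS98}. We run it on a fixed tree, so as to obtain a lower bound that is uniform in time for that tree.

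\begin{proposition}\label{prop:strong}
\begin{itemize}
\item[(i)] If $\psi_2(\lambda)>1$, then $\IP^*(\inf_{t\ge0}f_\cT(t)>0)>0$. This holds even at some $\lambda'<\lambda$, using only vertices of bounded degree.
\item[(ii)] If strong survival has positive probability, then $\psi_2(\lambda)=\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Take a block with $m:=\IE^*[\sum_{x\in\cX}g(x)^2]>1$. Throughout, we work at rate $\lambda'$ and use only vertices with at most $L$ children. For $y=(y_x)\in[0,1]^{\cX}$ define
\[
\Phi_\cT(y)=\mathrm E\Big[\max_{x\in\cX}g(x)^2B_x\Big],
\]
where the $B_x$ are independent Bernoulli variables with means $y_x$, and $\max\emptyset=0$. The function $\Phi_\cT$ is non-decreasing and affine in each coordinate. It also satisfies
\begin{equation}\label{eq:thin}
\Phi_\cT(\varepsilon y)\ge\varepsilon\,\Phi_\cT(y)\qquad\text{for }\varepsilon\in[0,1],
\end{equation}
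since an independent thinning of the $B_x$ retains a maximising index with probability $\varepsilon$.

Let $t>2S$. For an exit $x$, let $M_x$ be the event that $(x,s(x))\to(x,t-s(x))$ in $\cT_x$. Let $W_x$ be the event that both $(\rho,0)\to(x,s(x))$ and $(x,t-s(x))\to(\rho,t)$ in $\cH\cup\{x\}$. By (F1) and (F2), $\IP_\cT(W_x)\ge g(x)^2$.

The events $M_x$ are independent of each other and of the family $(W_x)$. If $M_x\cap W_x$ occurs, then $(\rho,0)\to(\rho,t)$. Among the exits for which $M_x$ occurs we pick one with the largest $g(x)$, and obtain
\begin{equation}\label{eq:recursion}
f_\cT(t)\ge\Phi_\cT\Big(\big(f_{\cT_x}(t-2s(x))\big)_{x\in\cX}\Big).
\end{equation}

On trees whose root has $k$ children, define $F_0\equiv1$ and $F_{n+1}(\cT)=\Phi_\cT((F_n(\cT_x))_x)$. The $F_n$ decrease to a limit $F$, which satisfies $F(\cT)=\Phi_\cT((F(\cT_x))_x)$.

The subtrees at the exits are independent and $\Phi_\cT$ is affine in each coordinate. Hence $\IE^*[F_{n+1}]=\varphi(\IE^*[F_n])$, where $\varphi(u)=\IE^*[\Phi_\cT(u,\dots,u)]$ is non-decreasing. From
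\[
\max_xg(x)^2B_x\ge\sum_xg(x)^2B_x-\sum_{x\ne x'}B_xB_{x'}
\]
we get $\varphi(u)\ge mu-L^{2r}u^2$. So $u_*=(m-1)L^{-2r}\in(0,1)$ satisfies $\varphi(u_*)\ge u_*$. By induction $\IE^*[F_n]\ge u_*$ for all $n$, and hence $\IE^*[F]\ge u_*>0$.

Put $\varepsilon=e^{-2S}$. We claim that $f_\cT(t)\ge\varepsilon F(\cT)$ for all $t$. For $t\le2S$ this holds because the root has no recovery mark in $[0,t]$ with probability at least $\varepsilon$. Since $s(x)\ge1$, the inequalities \eqref{eq:recursion} and \eqref{eq:thin} extend the claim from $[0,T]$ to $[0,T+2]$ for every $T\ge2S$. This proves (i).

(ii) Choose $\ell\ge2$ with $\pi_\ell>0$. Work under $\IP^*$, on the event that the first child $u$ of the root has $\ell$ children, and let $u_1,u_2$ be two of them. Let $Z$ be the $\IP_\cT$-probability that the infection reaches $u_1$ along the direct path and then survives strongly within $\cT_{u_1}$.

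By (F3) and the assumption, $Z>0$ with positive probability. Also $Z$ is independent of $\cT_{u_2}$. By (F4), we have $h(x)\ge Z$ for every vertex $x$. Counting only the vertices of $\cT_{u_2}$ gives $m_2(r)\ge c\,\mu^{r-2}$ for $r\ge3$, with $c>0$. Hence $\psi_2\ge\mu$, and Lemma~\ref{lem:supermult} gives equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criteria}]
By definition, $\psi_i>1$ exactly when $m_i(r)>1$ for some $r$. The $\IP_\cT$-probability of strong survival is at least $\limsup_tf_\cT(t)$. All three statements now follow from Propositions~\ref{prop:weak} and~\ref{prop:strong} and Lemma~\ref{lem:supermult}.
\end{proof}

\subsection{Complete convergence}

\begin{proposition}\label{prop:cc}
If $\lambda>\lambda_2$, then \eqref{eq:cc} holds for almost every infinite tree and all finite $C$.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:strong}(ii) and~\ref{prop:strong}(i), there is $c>0$ with $\IP(\inf_tf_\cT(t)\ge c)>0$. Call a vertex $y$ \emph{good} if $\inf_tf_{\cT_y}(t)\ge c$.

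Fix a typical infinite tree and finite sets $C$ and $C'$. Let $\cS$ be the event of survival from $C$, and put $\hat\cS_t=\{\bar\bfC_t\cap C'\neq\emptyset\}$. The latter is the event that the process run backwards in time from $C'\times\{t\}$ survives. We claim that
\begin{equation}\label{eq:symdiff}
\IP_\cT\Big(\{\bfC_t\cap C'\ne\emptyset\}\ \triangle\ (\cS\cap\hat\cS_t)\Big)\longrightarrow0 .
\end{equation}
If $\bfC_t\cap C'\ne\emptyset$, then the forward and the backward process both live for time $t$. The probability that either does so without surviving tends to zero. It remains to show that the two processes meet when both survive.

\textbf{Choice of meeting points.} Let $\varepsilon>0$, and choose $N$ with $3(1-c)^N\le\varepsilon$. By Lemma~\ref{lem:transfer}(ii), there are distinct vertices $u_1,u_2,u_3$ with infinite subtrees, all in one generation $r_0$ beyond $C\cup C'$.

Apply Lemma~\ref{lem:pioneer} with $\cE$ the event of strong survival. It gives $R$ such that, outside an event of probability $\varepsilon$, on $\cS$ there is an $\cE$-pioneer $x$ with $r_0\le|x|\le R$. By (F1), we can choose $R$ so that the same holds for the backward process.

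For $j=1,2,3$, use Lemma~\ref{lem:transfer}(ii) to pick a set $Y_j\subset\cT_{u_j}$ of $N$ good vertices, all in one generation beyond $R$. Let $\cT^j$ be $\cT$ with the subtrees $\cT_y$, $y\in Y_j$, removed.

\textbf{Both processes reach the same set $Y_j$.} The pioneer $x$ lies outside $\cT_{u_j}$ for at least two indices $j$. For such $j$, both $\cT_x$ and the path leading to $x$ lie in $\cT^j$. By (F4), each $y\in Y_j$ is then reached by a path that stays in $\cT^j$ until its last jump. Let $\tau_y$ be the earliest arrival time of such a path. Define $\hat\tau_y$ in the same way for the backward process, with time measured from $t$.

Among three indices, two sets of size at least two must intersect. So there is $T$, independent of $t$, with the following property. Outside an event of probability $4\varepsilon$, on $\cS\cap\hat\cS_t$ one of the events
\[
G_j=\{\tau_y\le T\text{ and }\hat\tau_y\le T\text{ for all }y\in Y_j\}
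\]
occurs.

\textbf{Connection.} Let $t>2T$. The times $\tau_y$ and $\hat\tau_y$, $y\in Y_j$, are determined by the marks outside the subtrees $\cT_y$, $y\in Y_j$. Condition on these marks, and suppose that $G_j$ holds. The events
\[
(y,\tau_y)\to(y,t-\hat\tau_y)\ \text{ in }\cT_y,\qquad y\in Y_j,
\]
are then independent, and each has probability at least $c$. Any one of them implies $\bfC_t\cap C'\neq\emptyset$. Hence
\[
\IP_\cT\big(\cS\cap\hat\cS_t\cap\{\bfC_t\cap C'=\emptyset\}\big)\le4\varepsilon+3(1-c)^N\le5\varepsilon,
\]
which proves \eqref{eq:symdiff}.

Finally, let $H$ be a set of edge configurations that depends on finitely many edges. By \eqref{eq:symdiff} and the mixing in (F1),
\[
\IP_\cT(\bfC_t\cap C'\neq\emptyset,\ \bfB_t\in H)\longrightarrow\theta_\cT(C)\,\IP_\cT(\bar\bfC_0\cap C'\ne\emptyset,\ \bfB_0\in H).
\]
Since $\bfB_t$ has law $\beta_\cT$ for all $t$, inclusion--exclusion gives \eqref{eq:cc}.
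\end{proof}

\subsection{Proofs of Theorem~\ref{thm:phases} and Corollary~\ref{cor:immun}}

\begin{proof}[Proof of Theorem~\ref{thm:phases}]
By Theorem~\ref{thm:criteria}(iii) and monotonicity in $\lambda$, survival has positive probability exactly when $\lambda>\lambda_1$. Likewise, strong survival has positive probability exactly when $\lambda>\lambda_2$. This gives (i). For $\lambda>\lambda_1$, Lemma~\ref{lem:transfer}(ii) and (F3) show that $\theta_\cT(\{\rho\})>0$ on almost every infinite tree.

In case (ii), by (F4), no vertex is infected at arbitrarily late times. Proposition~\ref{prop:weak} gives $\dim\Lambda=\log\psi_1>0$ on survival. Since $\psi_2\le1$, Lemma~\ref{lem:supermult} gives $\psi_1\le\sqrt\mu$.

In case (iii), apply Lemma~\ref{lem:pioneer} to the event of strong survival, and then use (F4). This shows that on survival every vertex is infected at arbitrarily late times. Complete convergence is Proposition~\ref{prop:cc}.

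It remains to prove continuity. We have $\theta(\lambda)=\inf_r\IP(\bfA\cap\cV_r\neq\emptyset)$. Whether generation $r$ is reached is decided on a finite tree, where even the process with rate $\lambda+1$ dies out. So only finitely many labels are involved, and almost surely none of them equals $\lambda$. Each term of the infimum is therefore continuous. Thus $\theta$ is upper semicontinuous and non-decreasing, hence right-continuous.

Left-continuity is clear for $\lambda\le\lambda_1$, where $\theta=0$. For $\lambda>\lambda_1$, fix $\lambda_0\in(\lambda_1,\lambda)$ and let $\cE$ be survival at rate $\lambda_0$. Almost surely on survival at rate $\lambda$ there is an $\cE$-pioneer. The path to it uses finitely many labels, all smaller than $\lambda$. So the process also survives at some rate below $\lambda$, and $\theta(\lambda)=\lim_{\lambda'\uparrow\lambda}\theta(\lambda')$.
\end{proof}

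\begin{proof}[Proof of Corollary~\ref{cor:immun}]
We use two known results.

The first is \cite[Theorem~2.1]{BKV}. Under our assumptions on $\zeta$, the penalised process with kernel $(nm)^{-a}$ survives strongly at every infection rate. The convention at the root changes the rates by a factor of at most two, and so does not affect this statement.

The second is Broman's coupling \cite{Broman}, in the form used in the proof of \cite[Proposition~3.3]{COSS}. The transmissions of a stationary edge stochastically dominate a Poisson process of rate $\lambda vp/(\lambda+v)$.

With $c=(1\wedge\kappa)\nu$ we have
\[
p(n,m)v(n,m)\ge c\,(n\vee m)^{\eta-\alpha(1+\sigma)}\ge c\,(nm)^{-a}.
\]
Apply Theorem~\ref{thm:criteria}(iii) to the penalised process with edge rates $\frac c2(nm)^{-a}$. It survives strongly with positive probability on the vertices of degree at most some $L$. Now let $\lambda\ge\max_{n,m\le L}v(n,m)$. On the edges between such vertices,
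\[
\frac{\lambda vp}{\lambda+v}\ge\frac{vp}{2}\ge\frac c2(nm)^{-a}.
\]
So the dynamical process survives strongly with positive probability at rate $\lambda$.
\end{proof}

\section{Proof in the regular tree setting}\label{sec:regular}

In this section $\zeta\equiv d$, and $p$ and $v<\infty$ are constant. The weight function below is that of Liggett \cite{Liggett96} and Stacey \cite{Stacey}. The additional difficulty is the memory of the edges.

\begin{proposition}\label{prop:regular}
If $\psi_1(\lambda)<\sqrt d$, then $\lambda<\lambda_2$.
\end{proposition}

\begin{proof}
Let $\IT\supset\cT$ be the regular tree of degree $d+1$, with origin $o=\rho$. Write $\|x\|$ for the distance from $o$ to $x$, and $B_R$ for the ball of radius $R$ around $o$. Put $b=\psi_1(\lambda)/d<d^{-1/2}$.

\textbf{A bound in space.} We first show that on $\IT$, with stationary edges,
\begin{equation}\label{eq:space}
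\IP\big((o,0)\to(x,t)\big)\le b^{\|x\|}\qquad\text{for all }x\text{ and }t.
\end{equation}
Let $r=\|x\|\ge1$, and let $u$ be the probability of this connection within $B_R$. In $\cT$, the ball of radius $R$ around any vertex of generation at least $R$ is a copy of $B_R$. Let $y$ be a vertex of generation $R+nr$. We concatenate $n$ such connections along the ancestors of $y$, in consecutive time intervals. By (F2), $h(y)\ge c\,u^n$, where $c>0$ does not depend on $n$. Hence $m_1(R+nr)\ge c(d^ru)^n$, which gives $u\le b^r$. Now let $R\to\infty$.

\textbf{The growth rate.} Fix an end of $\IT$. Define a height $\ell$ by $\ell(o)=0$, letting it drop by one with each step towards that end, and put $\phi(x)=d^{-\ell(x)/2}$. Then
\begin{equation}\label{eq:phi}
\sum_{z\sim y}\phi(z)=2\sqrt d\,\phi(y),\qquad\sum_{\|x\|=r}\phi(x)\le(r+1)d^{r/2}.
\end{equation}

Start the process from $\{o\}$ and give it recovery rate $\delta\ge1$. Write $\overline\IP$ for its law when all edges are initially open, and $\underline\IP$ when all are initially closed. Put
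\[
\overline w(t)=\sum_x\phi(x)\,\overline\IP(x\in\bfC_t),\qquad\underline w(t)=\sum_x\phi(x)\,\underline\IP(x\in\bfC_t).
\]
The process is additive, monotone in the edge configuration, and invariant under the automorphisms fixing the end. The Markov property therefore gives $\overline w(t+s)\le\overline w(t)\overline w(s)$. So $\gamma(\delta)=\lim_tt^{-1}\log\overline w(t)$ exists, and $\overline w(t)\ge e^{\gamma(\delta)t}$ for all $t$.

Comparison with branching random walk gives $\overline w(t)\le e^{(2\lambda\sqrt d-\delta)t}$. Extra recovery marks at rate $\varepsilon$ miss a given path of duration $t$ with probability $e^{-\varepsilon t}$. Hence $\gamma(\delta)-\varepsilon\le\gamma(\delta+\varepsilon)\le\gamma(\delta)$. Thus $\gamma$ is continuous, and it is negative for large $\delta$.

We claim that $\gamma(1)<0$. Suppose not, and fix $\delta\ge1$ with $\gamma(\delta)=0$. Then $\overline w\ge1$, and $\overline w$ grows subexponentially.

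\textbf{Open and closed starts.} Let $\bfC^R$ be the process in which exactly the edges of $B_R$ are initially open. Let $w_R(t)$ be its expected weight. Couple it to the process with all edges initially open, using the same marks.

Consider a path of the latter process that is not a path for $\bfC^R$. It must cross an edge outside $B_R$ before the first update of that edge. Say that the first such crossing goes from $y$ to $z$ at time $s$. Then $\|y\|\ge R$ and $y\in\bfC^R_{s-}$.

An edge outside $B_R$ that has not been updated is closed for $\bfC^R$. So the probability that $\{y,z\}$ has not been updated by time $s$ and that $y\in\bfC^R_{s-}$ is at most $e^{-vs}\,\overline\IP(y\in\bfC_s)$. We bound the rest of the path by opening all edges at time $s$. Summing over the infection marks and using \eqref{eq:phi} gives
\begin{equation}\label{eq:renewal}
\overline w(t)\le w_R(t)+\int_0^tK_R(s)\,\overline w(t-s)\,\mathrm ds,
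\end{equation}
where
\[
K_R(s)=2\lambda\sqrt d\,e^{-vs}\sum_{\|y\|\ge R}\phi(y)\,\overline\IP(y\in\bfC_s).
\]
Since $e^{-vs}\overline w(s)$ is integrable, $\varepsilon_R:=\int_0^\infty K_R(s)\,\mathrm ds\to0$ as $R\to\infty$.

Under $\underline\IP$, with some probability $c_R>0$, the origin is infected at time one and all edges of $B_R$ are open at that time. Together with \eqref{eq:space}, \eqref{eq:phi} and monotonicity, this gives
\begin{equation}\label{eq:closed}
c_R\,w_R(t)\le\underline w(t+1)\le\sum_{r\ge0}(r+1)(b\sqrt d)^r<\infty .
\end{equation}

Taking $R$ with $\varepsilon_R\le\frac12$ in \eqref{eq:renewal} shows that $M:=\sup_t\overline w(t)$ is finite. Next take $R$ with $\varepsilon_RM\le\frac12$. Since $\overline w\ge1$, we get $w_R\ge\frac12$. By \eqref{eq:closed}, $\inf_{t\ge1}\underline w(t)>0$.

The series in \eqref{eq:closed} bounds the contribution of each sphere to $\underline w$, uniformly in time. So some fixed ball is infected with probability bounded below, at all times $t\ge1$. From there the infection returns to $o$ in one time unit with probability bounded below. For $t\le2$, the origin simply fails to recover with probability at least $e^{-2\delta}$. Altogether,
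\begin{equation}\label{eq:persist}
c:=\inf_{t\ge0}\underline\IP(o\in\bfC_t)>0 .
\end{equation}

\textbf{The contradiction.} By \eqref{eq:persist}, the origin is infected at arbitrarily late times with $\underline\IP$-probability at least $c$. The proof of (F4) applies to any initial edge configuration. So each vertex $x$ is eventually infected with probability at least $c$.

When $x$ is first infected, the edge configuration dominates the closed one. By the strong Markov property and \eqref{eq:persist},
\[
\liminf_{t\to\infty}\underline\IP(x\in\bfC_t)\ge c^2\qquad\text{for every }x.
\]
This contradicts \eqref{eq:space} when $\|x\|$ is large. Hence $\gamma(1)<0$.

\textbf{Conclusion.} With $\delta=1$, there is $t_0$ such that $\overline w(t_0)<1$. By dominated convergence, $\overline w(t_0)$ is continuous in $\lambda$, so the inequality also holds at some $\lambda''>\lambda$. At that rate $\overline w$ decays exponentially. The expected total time for which $o$ is infected is then finite, so there is no strong survival on $\IT$, and hence none on $\cT$. Thus $\lambda_2\ge\lambda''>\lambda$.
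\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
The degrees are bounded, so $\lambda_1>0$. If $\lambda_1<\infty$, then $\psi_1(\lambda_1)\le1<\sqrt d$ by Theorem~\ref{thm:criteria}. Proposition~\ref{prop:regular} gives $\lambda_1<\lambda_2$.

If $\lambda_2<\infty$, the same proposition excludes $\psi_1(\lambda_2)<\sqrt d$. Theorem~\ref{thm:phases}(ii) then shows that at $\lambda=\lambda_2$ we have $\dim\Lambda=\log\psi_1(\lambda_2)=\frac12\log d$ almost surely on survival.
\end{proof}

\end{document}
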